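\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\T}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Holomorphic-antiholomorphic configurations]{The \L ojasiewicz inequality near holomorphic-antiholomorphic configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a \L ojasiewicz inequality with exponent greater than one for the Dirichlet energy of maps between 2-spheres, with no restriction on the bubbling. Near a bubble tree whose holomorphic and antiholomorphic parts have degrees $n_+, n_- \geq 1$, the inequality holds for every exponent below $2m/(2m-1)$, where $m = \min\{n_+,n_-\}$. This threshold is optimal. As an application, we show that every harmonic map flow from $S^2$ to $S^2$ has a unique limit and a unique set of bubble points at infinite time. The metrics on both spheres are only assumed to be smooth.
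\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
Fix smooth Riemannian metrics on two oriented 2-spheres, and let $A$ be the area of the second. For a map $u : S^2 \to S^2$ from the first to the second, consider the Dirichlet energy
\[
E(u) = \frac12 \int_{S^2} |du|^2 \, dV.
\]
Its negative $L^2$-gradient is the tension field $\T(u)$, and the harmonic map flow is the equation $\p_t u = \T(u)$. We write $\delta(u) = \|\T(u)\|_{L^2}$.

The energy density splits as $e_\p + e_{\pb}$, according to the complex-linear and antilinear parts of $du$. Every harmonic map $S^2 \to S^2$ is holomorphic or antiholomorphic \cite{EW76}, so its energy is a multiple of $A$. A sequence with bounded energy and $\delta \to 0$ subconverges to a bubble tree of such maps, in which both orientations may occur.

By Struwe \cite{Str85}, the flow has a global weak solution which is smooth for large $t$. Along suitable times $t_j \to \infty$, it converges to a harmonic ``body map'' away from finitely many bubble points. In the absence of bubbling, and for analytic targets, Simon's method \cite{Sim83} shows that the limit does not depend on the times chosen. The following question goes back to Topping \cite{Top97}.

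\vspace{2mm}
\noindent{\bf Question.} For a harmonic map flow from $S^2$ to $S^2$, are the body map and the bubble points independent of the sequence $t_j$? More strongly, does an inequality
\begin{equation}\label{loj}
|E(u) - nA| \leq C\, \delta(u)^\alpha, \qquad \alpha > 1,
\end{equation}
hold for all maps with energy near $nA$?
\vspace{2mm}

The earlier results concern round spheres. Topping \cite{Top97} proved (\ref{loj}) with $\alpha = 2$ when the body map and all bubbles share one orientation. He also showed that uniqueness can fail for other smooth targets. In \cite{Top04} he allowed both orientations, provided that they do not occur at the same bubble point and that the body map has nonzero derivative wherever a bubble of the opposite orientation is attached. Waldron \cite{Wal23} proved (\ref{loj}) with $\alpha = 1$ in general, and with some $\alpha > 1$ unless $u$ is nearly constant on an open set. He deduced convergence of the flow when the body map is nonconstant. For inequalities near a single bubble on surfaces of positive genus, see \cite{MRS24, Rup21}.

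The exponent $\alpha = 1$ is not enough to make the flow converge. To our knowledge, the Question has therefore remained open when the body map is constant, and the best exponent has not been known in general. We settle both points.

\subsection{Statement of results}
Let $n$ and $d$ be integers with $n \geq |d|$ and $n \equiv d \pmod 2$, and put
\[
m = \tfrac12 \left( n - |d| \right).
\]
A bubble tree of energy $nA$ and degree $d$ has holomorphic and antiholomorphic parts of degrees $n_\pm = (n \pm d)/2$, so $m = \min\{n_+, n_-\}$.

\begin{thm}\label{thm:main}
Let $0 < \alpha < \frac{2m}{2m-1}$ if $m \geq 1$, and let $\alpha = 2$ if $m = 0$. There is a constant $C$, depending on $n$, $\alpha$ and the metrics, such that every $u \in W^{2,2}(S^2,S^2)$ of degree $d$ with $|E(u) - nA| \leq A$ satisfies
\[
|E(u) - nA| \leq C \, \|\T(u)\|_{L^2}^\alpha .
\]
\end{thm}

Since $E(u) \geq |\deg u|\, A$, every map is covered by some $n$. The range of exponents cannot be enlarged, except possibly to include its endpoint.

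\begin{thm}\label{thm:sharp}
If $m \geq 1$, there are smooth maps $u_\rho$ of degree $d$ and constants $c, C > 0$ such that, as $\rho \searrow 0$,
\[
E(u_\rho) - nA = (c + o(1)) \rho^{2m}, \qquad \|\T(u_\rho)\|_{L^2} \leq C \rho^{2m-1}.
\]
In particular, Theorem \ref{thm:main} is false for every $\alpha > \frac{2m}{2m-1}$.
\end{thm}

The maps $u_\rho$ have constant body map. Thus the critical exponent is realized in the case left open by \cite{Wal23}.

\begin{cor}\label{cor:flow}
Let $u(t)$ be Struwe's solution of the harmonic map flow from $S^2$ to $S^2$, with any initial map of finite energy. There exist a harmonic map $u_\infty$, a finite set $S \subset S^2$, and positive integers $k_x$ for $x \in S$, as follows. As $t \to \infty$, we have $u(t) \to u_\infty$ in $L^2(S^2)$ and in $C^\infty_{loc}(S^2 \setminus S)$, and
\[
\tfrac12 |du(t)|^2 \, dV \rightharpoonup \tfrac12 |du_\infty|^2 \, dV + A \sum_{x \in S} k_x \, \boldsymbol{\delta}_x
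\]
as measures. If $nA = \lim E(u(t))$ and $d$ is the degree of $u(t)$ for large $t$, then
\begin{equation}\label{length}
\int_t^\infty \|\p_s u\|_{L^2} \, ds = O(t^{-\gamma})
\end{equation}
for every $\gamma < \frac{1}{2m-2}$ if $m \geq 2$, and for every $\gamma$ if $m \leq 1$.
\end{cor}

\subsection{Outline of the argument}
Our starting point is the method by which Waldron and Yin \cite{WY26}, extending \cite{Yin23}, obstruct instanton-anti-instanton bubbling for Yang-Mills connections. They expand one half of the curvature across a neck and pair it, through Stokes's theorem, with a deformation of the piece of opposite duality. The ADHM formula then shows that the pairing cannot vanish. Here $\p u$ and $\pb u$ take the place of the two halves of the curvature. The pairing measures the energy defect $E(u) - nA$, and the ADHM formula is replaced by a count of zeroes.

Consider a sequence $u_j$ with $\delta = \delta(u_j) \to 0$ that converges to a bubble tree. By a \emph{bubble} we mean a nonconstant component of the tree. Each bubble $b$ has a scale $r_b = r_{b,j}$, and a nonconstant body map counts as a bubble of scale $1$. Two bubbles are \emph{adjacent} if only necks and constant components lie between them. Precise definitions are in \S\ref{sec:bubbling}.

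\begin{thm}\label{thm:tree}
Let $n_+$ and $n_-$ be the total unsigned degrees of the holomorphic and antiholomorphic bubbles, and let $n = n_+ + n_-$. Fix $0 < \eps < 1$. The following hold for large $j$, with $C$ independent of $j$.

\vspace{2mm}
\noindent $(a)$ Let $\rho$ be the largest value of $\min\{r_b, r_c\}$ over adjacent bubbles $b, c$ of opposite orientation, or $\rho = 0$ if there are no such pairs. Then
\[
|E(u_j) - nA| \leq C \left( \delta^2 + \delta \rho^{1-\eps} \right).
\]

\noindent $(b)$ If $b$ is holomorphic, $c$ is antiholomorphic, and they are adjacent, then
\[
(r_b r_c)^{n_-} \leq C \delta\, r_b^{1-\eps} \qquad \text{and} \qquad (r_b r_c)^{n_+} \leq C \delta \, r_c^{1-\eps}.
\]
\end{thm}

Part $(b)$ gives $\rho^{2m-1+\eps} \leq C\delta$, and Theorem \ref{thm:main} then follows from $(a)$. We take from \cite{Top04} the use of the Hopf differential to control the product $e_\p e_{\pb}$. The idea of playing it against polynomial lower bounds is from \cite{Wal23}. The new feature of $(a)$ is that it needs no lower bound on $|du|$ between the bubbles, because the pairing can be evaluated at the scale of the smaller bubble.

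We now record the pairing. In an affine coordinate $w$ on the target, the metric is $\lambda(w)|dw|^2$. Let $\omega$ be its area form, and let $\theta$ be a primitive of $\omega$ on the $w$-plane. In a complex coordinate $z = x + iy$ on the domain,
\[
e_\p \, dV = \lambda(u) |u_z|^2 \, dx\,dy, \qquad e_{\pb} \, dV = \lambda(u)|u_{\bar z}|^2 \, dx\,dy, \qquad (e_\p - e_{\pb})\, dV = u^*\omega .
\]
We also have $\T(u) \, dV = 4 \tau(u) \, dx \, dy$, where
\[
\tau(u) = u_{z \bar z} + \Gamma(u) u_z u_{\bar z}, \qquad \Gamma = \p_w \log \lambda.
\]

\begin{lemma}\label{lemma:stokes}
Let $N \subset S^2$ be a compact domain whose boundary circles are divided into two families $\p_+ N$ and $\p_- N$. For smooth $v : N \to \C$, put
\begin{equation}\label{Jdef}
J(v) = \int_N e_{\pb}(v) \, dV + \int_{\p_- N} v^*\theta = \int_N e_{\p}(v) \, dV - \int_{\p_+ N} v^*\theta .
\end{equation}
For smooth $\sigma : N \to \C$, we have
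\begin{equation}\label{stokes}
\begin{split}
\left.\frac{d}{dt}\right|_{t = 0} J(v + t\sigma) = {} & -2 \Re \int_N \lambda(v) \bar\sigma \, \tau(v) \, dx\,dy \\
& - \Im \int_{\p_+ N} \lambda(v) \bar\sigma \, \pb v + \Im \int_{\p_- N} \lambda(v) \bar\sigma \, \p v .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The two expressions in (\ref{Jdef}) agree by Stokes's theorem. The variation of $\lambda(v)|v_{\bar z}|^2$ is
\[
2 \Re \left( \left( \lambda(v) \bar\sigma v_{\bar z} \right)_z - \lambda(v) \bar\sigma \tau(v) \right),
\]
and the first term integrates to $-\Im \int_{\p N} \lambda(v) \bar\sigma \, \pb v$. On each boundary circle, the variation of $\int v^*\theta$ is $\Im \int \lambda(v) \bar\sigma \, (\p v + \pb v)$. Adding these gives (\ref{stokes}).
\end{proof}

We will take $\p_+ N$ to face the holomorphic bubbles and $\p_- N$ the antiholomorphic ones. Each boundary term in (\ref{stokes}) then contains only the half of $dv$ that is small there.

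\section{Estimates on the two halves of the differential}

Replacing the domain metric by a round metric in the same conformal class preserves $E$ and changes $\delta$ by a bounded factor. Except in \S\ref{sec:flow}, we therefore take the domain to be the unit sphere.

\subsection{The Hopf differential}
The first estimate is due to Topping \cite{Top04}; we include the short proof.

\begin{lemma}\label{lemma:hopf}
Let $E(u) \leq \Lambda$ and $q = \sqrt{e_\p e_{\pb}}$. For $1 \leq p < 2$ and any ball $B_r \subset S^2$, we have
\[
\|q\|_{L^p(S^2)} \leq C_{p,\Lambda} \, \delta(u), \qquad \int_{B_r} q \, dV \leq C_\Lambda \, r \, \delta(u).
\]
\end{lemma}

\begin{proof}
The quadratic differential $\Phi = \lambda(u) u_z \overline{u_{\bar z}} \, dz^2$ has norm a constant multiple of $q$. It satisfies
\[
\left( \lambda(u) u_z \overline{u_{\bar z}} \right)_{\bar z} = \lambda(u) \left( \tau(u) \overline{u_{\bar z}} + u_z \overline{\tau(u)} \right),
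\]
so $\|\pb \Phi\|_{L^1} \leq C_\Lambda \delta(u)$. There are no nonzero holomorphic quadratic differentials on $S^2$. Hence $\pb$ has a left inverse, whose kernel is $O(1/\dist)$. The function $1/\dist(\cdot, y)$ is bounded in $L^p$, and its integral over $B_r$ is at most $Cr$, uniformly in $y$. Both claims follow.
\end{proof}

\subsection{Near a holomorphic map}
Where $\p u$ is of definite size, a bound on the product gives a bound on $\pb u$. Let $D_r \subset \C$ denote the disk of radius $r$.

\begin{lemma}\label{lemma:wrong}
Suppose that smooth maps $v_j : D_1 \to \C$ converge in $W^{2,2}(D_1)$ to a nonconstant holomorphic function $f$. For large $j$, the map $v = v_j$ satisfies
\[
\|v_{\bar z}\|_{L^2(D_{1/2})} \leq C \left( \|\tau(v)\|_{L^2(D_1)} + \|v_z v_{\bar z}\|_{L^1(D_1)} \right),
\]
with $C$ independent of $j$.
\end{lemma}

\begin{proof}
Write $\kappa$ for the quantity in parentheses; note that $\kappa \to 0$. Use Cauchy transforms on $D_1$ to solve
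\[
\varphi_{\bar z} = \Gamma(v) v_{\bar z}, \qquad \psi_z = \Gamma(v) v_z .
\]
Since $dv \to df$ in $L^4$, we have $\varphi \to 0$ uniformly, and $\psi$ is uniformly bounded. Now
\[
(e^\varphi v_z)_{\bar z} = e^\varphi \tau(v), \qquad (e^\psi v_{\bar z})_z = e^\psi \tau(v).
\]
Applying Cauchy transforms again, we find holomorphic functions $P$ and $Q$ with
\[
\| e^\varphi v_z - P \|_{L^2(D_1)} + \| e^\psi v_{\bar z} - \bar Q \|_{L^2(D_1)} \leq C\kappa .
\]
It follows that $P \to f'$ locally uniformly and that $\|PQ\|_{L^1(D_1)} \leq C\kappa$. By the mean-value inequality, $|PQ| \leq C\kappa$ on $D_{3/4}$. Choose a circle of radius between $1/2$ and $3/4$ on which $f' \neq 0$. Then $|Q| \leq C\kappa$ on this circle, and hence on $D_{1/2}$.
\end{proof}

\section{Standard bubbling analysis}\label{sec:bubbling}

We use the bubble-tree compactness theorem in the form below. The energy identity is due to Qing \cite{Qin95} and Ding-Tian \cite{DT95}, and the statement on oscillation to Qing-Tian \cite{QT97}; see also Lin-Wang \cite{LW98}.

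\begin{thm}\label{thm:bubbles}
Let $u_j : S^2 \to S^2$ be smooth maps with bounded energy and $\delta(u_j) \to 0$. After passing to a subsequence and choosing an affine coordinate $z$ on the domain, there are finitely many nonconstant harmonic maps $f_b : S^2 \to S^2$, finite sets $Z_b \subset S^2$, and maps $\psi_b(z) = x_b + r_b z$ depending on $j$, with $x_b$ bounded, as follows.

\vspace{2mm}
\noindent $(a)$ We have $u_j \circ \psi_b \to f_b$ in $W^{2,2}_{loc}(S^2 \setminus Z_b)$. Either $r_b \to 0$ and $\infty \in Z_b$, or $\psi_b$ is the identity and $\infty \notin Z_b$.

\vspace{2mm}
\noindent $(b)$ For $b \neq c$ there are points $z_{bc} \in Z_b$ and $z_{cb} \in Z_c$ such that $\psi_b^{-1} \circ \psi_c \to z_{bc}$ locally uniformly on $S^2 \setminus \{z_{cb}\}$.

\vspace{2mm}
\noindent $(c)$ For small $\eta > 0$, remove from $S^2$ the disk $|z - p| < \eta$ for each finite $p \in Z_b$, and the disk $|z| > 1/\eta$ if $\infty \in Z_b$. Let $\Omega_b$ be the image under $\psi_b$ of what remains. The sets $\Omega_b$ are disjoint for large $j$. On each component of $S^2 \setminus \bigcup_b \Omega_b$, the energy and the oscillation of $u_j$ tend to zero as $j \to \infty$ and then $\eta \to 0$.
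\end{thm}

In particular $E(u_j) \to (n_+ + n_-)A$, and $\deg u_j = n_+ - n_-$ for large $j$.

\begin{defn}
The components of $S^2 \setminus \bigcup_b \Omega_b$ are called \emph{gaps}. An \emph{end} of a gap is one of its boundary circles. Two bubbles are \emph{adjacent} if they border the same gap.

An end $i$ corresponds to a bubble $b$ and a point $p \in Z_b$. It inherits the orientation of $f_b$ and the scale $r_i = r_b$. We call it \emph{inner} if $p = \infty$ and \emph{outer} otherwise, and we give it the M\"obius coordinate
\[
\zeta_i = \frac{1}{\eta\, \psi_b^{-1}} \quad \text{(inner)}, \qquad \zeta_i = \frac{\psi_b^{-1} - p}{\eta} \quad \text{(outer)}.
\]
The gap is then $\bigcap_i \{ |\zeta_i| < 1 \}$. The \emph{collar} of the end is $K_i = \{ \frac12 \leq |\zeta_i| \leq 4 \}$.
\end{defn}

By $(c)$, the values $f_b(p)$ agree at all ends of a given gap. On that gap we use an affine coordinate $w$ on the target centered at this value. We now fix $\eta$ small enough that every gap has the following properties for large $j$.

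\begin{enumerate}
\item[(G1)] We have $|u_j| \leq 1$ on $\bigcap_i \{|\zeta_i| \leq 4\}$, and $u_j \to f_i(\zeta_i)$ uniformly on $K_i$. Here $f_i$ is holomorphic or antiholomorphic on $\overline{D_4}$. It vanishes only at $0$, to an order $k_i$ not exceeding the unsigned degree of the bubble.
\item[(G2)] Distinct ends $i \neq l$ belong to distinct bubbles, and $\zeta_i \to 0$ uniformly on the disk $\{ |\zeta_l| \geq \frac12 \}$.
\item[(G3)] On $K_i$, the norm $|d\zeta_i|$ is comparable to $1/r_i$. If $i$ is inner, with center $x_i = x_b$, then $|\zeta_i| \leq C r_i / \dist(\cdot, x_i)$ on $S^2$.
\item[(G4)] There is at most one outer end, and if there is one it has the largest scale.
\end{enumerate}

Property (G1) follows from $(a)$ and $(c)$, and (G2) from $(b)$. Properties (G3) and (G4) follow from (G2) and the formulas for $\zeta_i$. From now on we write $u = u_j$ and $\delta = \delta(u_j)$. Constants may depend on the sequence, on $\eta$ and on $\eps$, but never on $j$.

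\begin{prop}\label{prop:wrong}
Let $b$ be a holomorphic bubble and $K \subset S^2 \setminus Z_b$ a compact set. Then
\[
\int_{\psi_b(K)} e_{\pb}(u) \, dV \leq C_K \, \delta^2 r_b^2 .
\]
For an antiholomorphic bubble, the same bound holds for $e_\p$.
\end{prop}

\begin{proof}
Cover $K$ by finitely many small disks, each mapped by $f_b$ into a bounded part of an affine chart, and let $v = u \circ \psi_b$. On each disk, scaling gives $\|\tau(v)\|_{L^2} \leq C r_b \delta$, and Lemma \ref{lemma:hopf} gives $\|v_z v_{\bar z}\|_{L^1} \leq C r_b \delta$. Apply Lemma \ref{lemma:wrong}. The antiholomorphic case follows by reversing the orientation of the target.
\end{proof}

\section{Proof of Theorem \ref{thm:tree}}

\subsection{Expansion on a gap}
Fix a gap, and let $I_+$ and $I_-$ be its sets of holomorphic and antiholomorphic ends. Let $\chi_i = \chi(|\zeta_i|)$, where $\chi$ is a fixed cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put $X = \prod_i \chi_i$. By (G2), $X = \chi_i$ on $K_i$.

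Define functions $F_i$ and $G_i$ on $S^2$ by
\[
\pb F_i = u \, \pb \chi_i \quad (i \in I_+), \qquad \p G_i = u \, \p \chi_i \quad (i \in I_-),
\]
normalized to vanish at the point $\zeta_i = 0$. Explicitly,
\[
G_i(\zeta) = \frac1\pi \int_{\C} (u \, \p_\zeta \chi_i)(\xi) \left( \frac{1}{\bar\zeta - \bar\xi} + \frac{1}{\bar\xi} \right) d^2\xi
\]
in the coordinate $\zeta_i$, and similarly for $F_i$. Thus $G_i$ is antiholomorphic outside $\{2 \leq |\zeta_i| \leq 3\}$. If $u$ is replaced by $f_i$, the solution is $\chi_i f_i$. By (G1), we conclude that
\begin{equation}\label{Gi}
G_i \to \chi_i f_i \ \text{ uniformly on } S^2, \qquad |G_i| \leq C \min\{1, |\zeta_i|\}.
\end{equation}
Let $F = \sum F_i$ and $G = \sum G_i$, and define the remainder
\[
R = Xu - F - G.
\]
On the set $\bigcap_i \{|\zeta_i| < 2\}$, the function $F$ is holomorphic, $G$ is antiholomorphic, and $u = F + G + R$. In particular,
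\begin{equation}\label{split}
\pb u = \pb G + \pb R \quad \text{on } \textstyle\bigcap_i \{|\zeta_i| < 2\}.
\end{equation}

\begin{lemma}\label{lemma:R}
We have $\|dR\|_{L^s(S^2)} \leq C_s \delta$ for every $s < \infty$. In particular,
\[
\|dR\|_{L^2(K_i)} \leq C \delta \, r_i^{1-\eps}.
\]
\end{lemma}

\begin{proof}
Differentiating the equations for $F_i$ and $G_i$, we find
\[
R_{z\bar z} = X u_{z \bar z} + \sum_{i \in I_+} (\chi_i)_z \, u_{\bar z} + \sum_{i \in I_-} (\chi_i)_{\bar z} \, u_z .
\]
Since $|u| \leq 1$ on the support of $X$, the first term contributes at most $C(|\T(u)| + q)$ to $|\Delta R|$. By (G3) and Proposition \ref{prop:wrong}, each remaining term contributes a function of $L^2$-norm at most $C r_i^{-1} \cdot \delta r_i$. Lemma \ref{lemma:hopf} now gives $\|\Delta R\|_{L^p} \leq C_p \delta$ for all $p < 2$. The first claim follows from the $W^{2,p}$ estimate and the Sobolev inequality. The second follows from H\"older's inequality with $s = 2/\eps$, since $K_i$ has area $O(r_i^2)$.
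\end{proof}

\subsection{The energy defect}

\begin{proof}[Proof of Theorem \ref{thm:tree}$a$]
By Proposition \ref{prop:wrong}, Lemma \ref{lemma:R} and Fubini's theorem, we can choose at each end a circle $\gamma_i = \{|\zeta_i| = t_i\}$, with $1 < t_i < 2$, such that
\begin{equation}\label{circles}
\begin{split}
\int_{\gamma_i} \left( |\pb u| + |dR| \right) d\ell & \leq C \delta \, r_i^{1-\eps} \qquad (i \in I_+), \\
\int_{\gamma_i} \left( |\p u| + |dR| \right) d\ell & \leq C \delta \, r_i^{1-\eps} \qquad (i \in I_-).
\end{split}
\end{equation}
Enlarge each gap to $N = \bigcap_i \{|\zeta_i| \leq t_i\}$, and shrink the regions $\Omega_b$ accordingly. Orient the circles as the boundary of $N$, and let $\p_\pm N = \bigcup_{i \in I_\pm} \gamma_i$. Let $J_N$ be the functional (\ref{Jdef}).

\vspace{2mm}
{\bf Step 1.} We claim that
\begin{equation}\label{sumJ}
E(u) - nA = 2 \sum_N J_N(u) + O(\delta^2).
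\end{equation}
Let $b$ be an antiholomorphic bubble of degree $-d_b$. Extend $u|_{\Omega_b}$ over each complementary disk by a map into the chart of the gap bordering there. The resulting map of $S^2$ has the same degree as $f_b$. Hence
\[
\int_{\Omega_b} u^*\omega + \sum_{\gamma_i \subset \p \Omega_b} \int_{\gamma_i} u^*\theta = -d_b A.
\]
With Proposition \ref{prop:wrong}, this gives
\[
\int_{\Omega_b} e_{\pb} \, dV = d_b A + \sum_{\gamma_i \subset \p \Omega_b} \int_{\gamma_i} u^*\theta + O(\delta^2).
\]
For a holomorphic bubble, $\int_{\Omega_b} e_{\pb} \, dV = O(\delta^2)$. Summing over all bubbles and gaps, we obtain
\[
\int_{S^2} e_{\pb} \, dV = n_- A + \sum_N J_N(u) + O(\delta^2).
\]
Since $E(u) = 2 \int e_{\pb} \, dV + (n_+ - n_-)A$, the claim follows.

\vspace{2mm}
{\bf Step 2.} Fix a gap $N$. By (\ref{Jdef}), the number $J_N(u)$ does not change if the orientation of the target is reversed. We may therefore assume that an end of largest scale is holomorphic, if there are any ends. By (G4), every $i \in I_-$ is then inner, and $r_i \leq \rho$ by the definition of $\rho$. From (\ref{Gi}) and (G3),
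\begin{equation}\label{Gdecay}
|G| \leq C \sum_{i \in I_-} \min \left\{ 1, \frac{\rho}{\dist(\cdot, x_i)} \right\}, \qquad \|G\|_{L^{2/(1-\eps)}} \leq C \rho^{1-\eps}.
\end{equation}
We deform $u$ by scaling its antiholomorphic part. On $N$, let
\[
v_t = u - (1-t) G, \qquad 0 \leq t \leq 1.
\]
These maps are uniformly bounded. By (\ref{split}),
\begin{equation}\label{vt}
\p v_t = \p u, \qquad \pb v_t = t \, \pb u + (1-t) \, \pb R, \qquad (v_t)_{z\bar z} = u_{z \bar z}.
\end{equation}

At $t = 0$, Lemma \ref{lemma:R} gives $\int_N e_{\pb}(v_0) \, dV \leq C\delta^2$. For $i \in I_-$, the closed curve $v_0(\gamma_i)$ has length $O(\delta)$ by (\ref{circles}), so $\int_{\gamma_i} v_0^*\theta = O(\delta^2)$. Therefore
\begin{equation}\label{J0}
|J_N(v_0)| \leq C \delta^2.
\end{equation}

\vspace{2mm}
{\bf Step 3.} Apply Lemma \ref{lemma:stokes} with $v = v_t$ and $\sigma = G$. Using (\ref{vt}), we get
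\begin{equation*}
\begin{split}
\left| \frac{d}{dt} J_N(v_t) \right| \leq {} & C \int_N |G| \left( |\T(u)| + q + |du|\,|dR| \right) dV \\
& + C \sum_{l \in I_+} \int_{\gamma_l} |G| \left( |\pb u| + |dR| \right) d\ell + C \sum_{i \in I_-} \int_{\gamma_i} |G| \, |\p u| \, d\ell .
\end{split}
\end{equation*}
We show that each of the three terms is $O(\delta \rho^{1-\eps})$.

In the first term, the factor in parentheses is $O(\delta)$ in $L^{2/(1+\eps)}$. This follows from Lemmas \ref{lemma:hopf} and \ref{lemma:R}, since $du$ is bounded in $L^2$. Now use (\ref{Gdecay}) and H\"older's inequality.

For the second term, (G2) and (G3) show that $\gamma_l$ lies at distance at least $r_l/C$ from each center $x_i$ with $i \in I_-$. By (\ref{circles}) and (\ref{Gdecay}), the integral over $\gamma_l$ is at most
\[
C \min\{1, \rho/r_l\} \, \delta \, r_l^{1-\eps} \leq C \delta \rho^{1-\eps}.
\]

The third term is controlled by (\ref{circles}), because $G$ is bounded and $r_i \leq \rho$.

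Integrating in $t$ and using (\ref{J0}), we obtain $|J_N(u)| \leq C(\delta^2 + \delta \rho^{1-\eps})$. The result follows from (\ref{sumJ}).
\end{proof}

\subsection{The obstruction}

\begin{proof}[Proof of Theorem \ref{thm:tree}$b$]
By symmetry, it suffices to prove the first inequality. Consider the gap bordered by $b$ and $c$, and call the corresponding ends $1 \in I_+$ and $2 \in I_-$. We show that $G$ is almost constant at the first end, and then that it has too few zeroes for this to happen unless the inequality holds.

\vspace{2mm}
{\bf Step 1.} On the annulus $1 < |\zeta_1| < 2$, equation (\ref{split}), Proposition \ref{prop:wrong} and Lemma \ref{lemma:R} give $\|dG\|_{L^2} \leq C \delta r_b^{1-\eps}$. Hence the oscillation of $G$ on the circle $|\zeta_1| = 3/2$ is at most $C\delta r_b^{1-\eps}$. By (G2), $G$ is antiholomorphic on the whole disk $\{|\zeta_1| > 1\}$. Let $G_*$ be its value at $\zeta_1 = \infty$, and put
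\[
H = \overline{G - G_*}.
\]
The maximum principle gives
\begin{equation}\label{Hsmall}
|H| \leq C \delta \, r_b^{1-\eps} \quad \text{on } \{|\zeta_1| \geq 2\}.
\end{equation}

\vspace{2mm}
{\bf Step 2.} The function $H$ is holomorphic on $\bigcap_{i \in I_-} \{|\zeta_i| < 2\}$. By (\ref{Gi}) and (G2), we have $G_* \to 0$, and $H \to \bar f_i$ uniformly on $\{\frac12 \leq |\zeta_i| \leq 2\}$ for each $i \in I_-$. So $H$ is bounded away from zero on these annuli and has winding number $k_i$ there. By the argument principle, $H$ has exactly
\[
k = \sum_{i \in I_-} k_i \leq n_-
\]
zeroes in $U = \bigcap_{i \in I_-} \{|\zeta_i| \leq 1\}$, counted with multiplicity. Call them $y_1, \ldots, y_k$.

Define $h = \log|H|$ on $U$. Extend $h$ to $S^2$ by multiplying $\log|H|$ with a fixed cutoff in each annulus $1 \leq |\zeta_i| \leq 3/2$, $i \in I_-$, and setting $h = 0$ beyond. Then
\begin{equation}\label{laph}
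\Delta h = 2\pi \sum_{\nu = 1}^k \boldsymbol{\delta}_{y_\nu} - \sum_{i \in I_-} \mu_i .
\end{equation}
Here $\mu_i$ is a signed measure on the $i$-th annulus, with total mass $2\pi k_i$ and with total variation bounded independently of $j$.

\vspace{2mm}
{\bf Step 3.} Choose a M\"obius coordinate $y$ in which
\[
\{|\zeta_2| \geq 1\} = \{|y| \leq a\}, \qquad \{|\zeta_1| \geq 2\} = \{|y| \geq 1\},
\]
where $0 < a < 1$. By (G3), these disks contain spherical balls of radii comparable to $r_c$ and $r_b$. The modulus of the annulus between two balls of given radii is largest when their centers are antipodal. Therefore
\begin{equation}\label{modulus}
a \geq r_b r_c / C.
\end{equation}
Let $\phi$ be $\log|y|$ truncated to the range $[\log a, 0]$. Then $\Delta \phi$ is the angular measure on the circle $|y| = a$ minus the angular measure on $|y| = 1$, each of mass $2\pi$.

The oscillation of $\phi$ on the support of each $\mu_i$ is bounded. For $i = 2$, $\phi$ is constant there. For $i \neq 2$, the zero and the pole of $y$ lie in $\{|\zeta_i| \leq \frac12\}$ by (G2), so $\log|y|$ has bounded oscillation on $\{|\zeta_i| \geq 1\}$. Pairing (\ref{laph}) with $\phi$, and using $\log a \leq \phi \leq 0$, we get
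\[
\int_{|y| = a} h \, d\arg y - \int_{|y| = 1} h \, d\arg y = \int \phi \, \Delta h \leq 2\pi k \log \frac1a + C.
\]
On $|y| = a$ we have $h \geq -C$, by Step 2. On $|y| = 1$ we have $h \leq \log (C\delta r_b^{1-\eps})$, by (\ref{Hsmall}). Hence $a^k \leq C \delta r_b^{1-\eps}$. Since $k \leq n_-$ and $a < 1$, the result follows from (\ref{modulus}).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Suppose that the theorem fails for some $n$, $d$ and $\alpha$. Smooth maps are dense in $W^{2,2}$, so there are smooth maps $u_j$ of degree $d$ with
\begin{equation}\label{contra}
j \, \delta(u_j)^\alpha < |E(u_j) - nA| \leq \tfrac32 A .
\end{equation}
Then $\delta = \delta(u_j) \to 0$, and we pass to a subsequence as in Theorem \ref{thm:bubbles}. The integer $n_+ + n_-$ differs from $n$ by at most one, and both have the parity of $d$. So $n_+ + n_- = n$ and $\min\{n_+,n_-\} = m$.

If $m = 0$, then $\rho = 0$. Theorem \ref{thm:tree}$a$ gives $|E(u_j) - nA| \leq C\delta^2$, contradicting (\ref{contra}).

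Let $m \geq 1$, and assume by symmetry that $m = n_-$. Choose adjacent bubbles $b$ and $c$, with $b$ holomorphic and $c$ antiholomorphic, such that $\min\{r_b, r_c\} = \rho$. By Theorem \ref{thm:tree}$b$,
\[
\rho^{2m-1+\eps} \leq r_b^{m-1+\eps} \, r_c^m \leq C\delta .
\]
Substituting this into Theorem \ref{thm:tree}$a$, we obtain
\[
|E(u_j) - nA| \leq C \left( \delta^2 + \delta^{1 + \frac{1-\eps}{2m-1+\eps}} \right) \leq C \, \delta^{\frac{2m}{2m-1+\eps}} .
\]
For small $\eps$ the last exponent exceeds $\alpha$, which again contradicts (\ref{contra}). \qed

\section{Proof of Theorem \ref{thm:sharp}}

After a reflection of the domain, we may assume $d \geq 0$. Let $k = m + d$. Put $\kappa = 0$ if $d = 0$ and $\kappa = 1$ otherwise. In affine coordinates on both spheres, define
\[
u = u_\rho = f - \bar g, \qquad f = \left( \frac{\rho}{z} \right)^m + \kappa \left( \frac{\rho}{z} \right)^k, \qquad g = (\rho z)^m .
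\]
The function $1/u$ is smooth near $z = 0$ and near $z = \infty$, with local degrees $k$ and $-m$. So $u$ is a smooth map of degree $d$.

Since $u_{z \bar z} = 0$, we have $\tau(u) = -\Gamma(u) f' \, \overline{g'}$. The function $\Gamma$ is bounded on $\C$, and $\sqrt{\lambda(w)}$ is comparable to $(1+|w|^2)^{-1}$. On $|z| \leq 1$, it follows that
\[
|\T(u)| \leq C \, \frac{|f'|}{1 + |f|^2} \, |g'| \leq C \, \frac{\rho^m}{(\rho + |z|)^{m+1}} \, \rho^m |z|^{m-1} \leq \frac{C \rho^{2m}}{(\rho + |z|)^2}.
\]
The same bound holds on $|z| \geq 1$ in the coordinate $1/z$, with the roles of $f$ and $g$ exchanged. Integrating gives $\|\T(u)\|_{L^2} \leq C\rho^{2m-1}$.

On the unit circle we have $u = \kappa \rho^k z^{-k}$, so $\int_{|z| = 1} u^*\theta = o(\rho^{2m})$. Hence
\[
\int_{|z| \leq 1} u^*\omega = kA + o(\rho^{2m}), \qquad \int_{|z| \geq 1} u^*\omega = -mA + o(\rho^{2m}).
\]
As $\rho \to 0$, we have $u \to 0$ pointwise on $\C \setminus \{0\}$. By dominated convergence, each of
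\[
\int_{|z| \leq 1} e_{\pb} \, dV \qquad \text{and} \qquad \int_{|z| \geq 1} e_{\p} \, dV
\]
equals $(\pi m \lambda(0) + o(1)) \rho^{2m}$. The energy density is $u^*\omega + 2e_{\pb} \, dV$, and is also $-u^*\omega + 2 e_\p \, dV$. Using the first form inside the unit circle and the second outside, we conclude that
\[
E(u) = (k + m) A + \left( 4\pi m \lambda(0) + o(1) \right) \rho^{2m}.
\]
Since $k + m = n$, this proves the theorem. \qed

\section{Proof of Corollary \ref{cor:flow}}\label{sec:flow}

By \cite{Str85}, the solution is smooth for large $t$. Its degree $d$ is then constant, and $\frac{d}{dt}E(u(t)) = -\delta(t)^2$, where $\delta(t) = \|\p_t u\|_{L^2}$. Choose times $t_j \to \infty$ with $\delta(t_j) \to 0$. By Theorem \ref{thm:bubbles}, the energy decreases to a value $nA$ with $n \geq |d|$ and $n \equiv d \pmod 2$.

Let $D(t) = E(u(t)) - nA \geq 0$. If $D$ vanishes at a finite time, the flow is stationary from then on, so assume $D > 0$. Take $1 < \alpha < 2$, with $\alpha < \frac{2m}{2m-1}$ if $m \geq 1$. Theorem \ref{thm:main} gives $D \leq C\delta^\alpha$ for large $t$. Following \cite{Sim83}, we deduce
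\[
D' \leq -c D^{2/\alpha}, \qquad -\left( D^{1 - 1/\alpha} \right)' \geq c \, \delta .
\]
The first inequality gives $D = O(t^{-\alpha/(2-\alpha)})$. The second then gives
\[
\int_t^\infty \delta(s) \, ds \leq C D(t)^{1 - 1/\alpha} = O\left( t^{-\frac{\alpha - 1}{2 - \alpha}} \right).
\]
As $\alpha$ increases to its upper limit, the exponent $\frac{\alpha-1}{2-\alpha}$ tends to $\frac{1}{2m-2}$ if $m \geq 2$, and to infinity if $m \leq 1$. This proves (\ref{length}). In particular, $u(t)$ converges in $L^2$ to a map $u_\infty$.

For any $C^1$ function $\varphi$ on $S^2$, the local energy identity reads
\[
\frac{d}{dt} \int \tfrac12 |du|^2 \varphi \, dV = -\int |\p_t u|^2 \varphi \, dV - \int \langle \p_t u, du(\nabla \varphi) \rangle \, dV .
\]
The right-hand side is bounded by $C_\varphi (\delta^2 + \delta)$, which is integrable in time. So the energy measures converge weakly as $t \to \infty$. Applying Theorem \ref{thm:bubbles} along the times $t_j$, we see that $u_\infty$ is harmonic and that the limit measure has the stated form.

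Finally, each point outside $S$ has a neighborhood in which the energy of $u(t)$ is small for all large $t$. Struwe's $\eps$-regularity theorem \cite{Str85} bounds all derivatives of $u(t)$ on a smaller neighborhood, uniformly in $t$. Together with convergence in $L^2$, this gives convergence in $C^\infty_{loc}(S^2 \setminus S)$. \qed

\section{Discussion}

This section contains only remarks. We first compare our pairing with the Yang-Mills obstruction. On a single neck, write
\[
u \approx \sum_{k \geq 1} a_k z^{-k} + \sum_{k \geq 1} \overline{b_k z^k},
\]
with a holomorphic bubble inside and an antiholomorphic map outside. To leading order, $J(u)$ is a multiple of $\Re \sum_k k\, a_k b_k$. The term $a_1 b_1$ pairs the derivative of the bubble at infinity with the derivative of the outer map at the bubble point. It is the counterpart of the curvature pairings in \cite{Yin23, WY26, Gau26}. Topping's nondegeneracy hypothesis in \cite{Top04} is the condition $b_1 \neq 0$. Without it, any of the higher terms may dominate. The functional $J$ treats all of them at once, and the count of zeroes shows that the worst case is the term $k = m$ of Theorem \ref{thm:sharp}.

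Three questions are not answered here.

\begin{enumerate}
\item We have not determined whether Theorem \ref{thm:main} holds at the endpoint $\alpha = \frac{2m}{2m-1}$. The loss of $\eps$ enters because Lemma \ref{lemma:hopf} falls just short of an $L^2$ bound.
\item Corollary \ref{cor:flow} determines the body map, the bubble points, and the energy at each point. It does not assert that the individual rescaled bubbles converge.
\item The domain being a sphere is essential to Lemma \ref{lemma:hopf}. In positive genus the Hopf differential has a holomorphic part that is not controlled by the tension, and it would have to be included in the expansion on each gap.
\end{enumerate}

\end{document}
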